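\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}
\newtheorem{cor}[lem]{Corollary}

\title{The Marques--Neves inequality for surfaces of arbitrary genus in Cartan--Hadamard three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed connected surface with $\int H^2<8\pi^2$ in a Cartan--Hadamard three-manifold is an embedded sphere. Hence the lower bound of Marques and Neves holds, for every positive genus, in all complete simply connected three-manifolds of nonpositive curvature. The constant is optimal in each of them. We also obtain the sharp inequality under a negative curvature bound and characterize the case of equality. The proof rests on a new five-parameter family of sets in the round three-sphere, formed by unions and intersections of dilates of the enclosed region, whose perimeter is controlled by Hessian comparison alone. As an application we get a lower bound, uniform in the genus, for the Willmore energy of small surfaces in any compact three-manifold.
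\end{abstract}

\begin{center}
{\bf AMS subject classification:} 49Q10, 53C21, 53C42, 35J61.
\end{center}

\section{Introduction}

This paper determines the least Willmore energy compatible with nontrivial topology for surfaces in a simply connected three-manifold of nonpositive curvature.

For a smooth closed surface $\Sigma$ immersed in a Riemannian three-manifold $(M,g)$ and for $\kappa\in\R$, set
\[
W(\Sigma):=\int_\Sigma H^2\,d\sigma,\qquad W_\kappa(\Sigma):=W(\Sigma)+4\kappa|\Sigma|,
\]
where $H$ is the sum of the principal curvatures and $|\Sigma|$ is the area. In the simply connected space form $\M_\kappa$ of curvature $\kappa$, the functional $W_\kappa$ is conformally invariant. A \emph{Clifford torus} in $\M_\kappa$ is a closed surface which some conformal embedding $\M_\kappa\to S^3$ maps onto $S^1(1/\sqrt2)\times S^1(1/\sqrt2)$. It has $W_\kappa=8\pi^2$.

Willmore \cite{Will} conjectured that no torus in $\R^3$ has smaller energy. After contributions by Li--Yau \cite{LY}, Montiel--Ros \cite{MonRos}, Ros \cite{Ros} and others, Marques and Neves \cite{MN} proved this bound for all closed surfaces of positive genus. Very recently Ni and Wang \cite{NW} obtained it for tori in round spheres of any dimension. Their argument uses Fourier analysis on the flat torus and is specific to genus one. For non-orientable surfaces in round spheres, see Bernstein--Ketover \cite{BK}.

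In curved ambient spaces the theory began with Willmore spheres, see for instance \cite{KMS,LM,MR}. Ikoma, Malchiodi and Mondino \cite{IMM1,IMM2} then constructed area-constrained Willmore tori of small area. In \cite[Sections 4.1 and 5.1]{IMM1} they show that the symmetric Clifford torus with axis $\nu$, scaled by $\e$ and exponentiated at a point $x$, has energy
\begin{equation}\label{eq:IMM}
8\pi^2-4\sqrt2\,\pi^2\big(\Sc_x-\Ric_x(\nu,\nu)\big)\e^2+O(\e^3).
\end{equation}
So the Euclidean bound fails as soon as the scalar curvature is positive somewhere, while negative sectional curvature raises the energy of these tori. This leads to the global question of whether nonpositive curvature forces $W\ge8\pi^2$ for all surfaces of positive genus, whatever their size.

The corresponding statements for the lower threshold $16\pi$ are known. Willmore's inequality $W\ge16\pi$ holds in Cartan--Hadamard manifolds and is closely tied to isoperimetric comparison, see Kleiner \cite{Kl}, Ritor\'e \cite{Rit} and Schulze \cite{Schu}. So does the Li--Yau inequality, see Scharrer \cite{Scha}, LeFloch \cite{LeF} and their references. These estimates do not detect the genus of an embedded surface. Our main result does.

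\begin{thm}\label{t:1}
Let $(M,g)$ be a complete simply connected three-manifold with sectional curvature at most $\kappa\le0$. Let $\Sigma$ be a closed connected surface immersed in $M$ and not diffeomorphic to $S^2$. Then
\[
\int_\Sigma H^2\,d\sigma+4\kappa|\Sigma|\ \ge\ 8\pi^2 .
\]
Equality holds if and only if $\Sigma$ is embedded and the compact domain it bounds is isometric, as a Riemannian manifold with boundary, to the one bounded by a Clifford torus in $\M_\kappa$.
\end{thm}

\begin{rem}
No lower curvature bound and no bound on the genus are assumed. By \eqref{eq:IMM}, the constant $8\pi^2$ is optimal in every $M$. The proof uses the theorem of Marques and Neves in the round $S^3$. It does not give the best constant for a fixed genus $p\ge2$, nor does it cover $\kappa>0$.
\end{rem}

Since all genera are allowed, the theorem applies to surfaces whose topology is not known in advance, such as boundaries of isoperimetric regions. Ros \cite{Ros2} used the Euclidean inequality in a similar way.

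\begin{cor}
In the setting of Theorem \ref{t:1}, let $\Sigma$ be any closed connected oriented immersed surface of constant mean curvature which is stable under volume-preserving variations. If $\int_\Sigma(6\kappa-\Sc)\,d\sigma<4\pi(3\pi-8)$, then $\Sigma$ is an embedded sphere.
\end{cor}

Indeed, the estimate of Christodoulou--Yau \cite{CY} gives $W+\frac23\int_\Sigma\Sc\,d\sigma\le\frac{64\pi}3$ for stable surfaces of any genus. Hence $W_\kappa<8\pi^2$, and Theorem \ref{t:1} and Lemma \ref{l:J} (iii) apply.

A conformal change of metric turns Theorem \ref{t:1} into a statement with no sign condition on the curvature.

\begin{thm}\label{t:2}
Let $(M,g)$ be a compact three-manifold without boundary, and let $\kappa\in\R$ be the maximum of its sectional curvature. There is $C=C(M,g)$ such that every closed connected immersed surface $\Sigma$ not diffeomorphic to $S^2$ satisfies
\[
W(\Sigma)\ge8\pi^2-4\kappa|\Sigma|-C|\Sigma|^2 .
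\]
\end{thm}

We now describe the proof and the plan of the paper. Marques and Neves associate with $\Sigma\subset S^3$ a five-parameter family of surfaces of area at most $W_1(\Sigma)/4$, and they recover the genus as a degree on the boundary of the parameter space. We keep this scheme, but their family is not available. Four of its parameters are M\"obius maps. The fifth moves along parallel surfaces, whose area is controlled by a \emph{lower} Ricci bound.

Let $\Omega$ be the region enclosed by $\Sigma$, and take $\kappa=0$ for simplicity. Our family is
\[
\bigcup_{a\le t\le b}e^t\exp_x^{-1}(\Omega)\quad(a\le b),\qquad\quad\bigcap_{b\le t\le a}e^t\exp_x^{-1}(\Omega)\quad(b\le a),
\]
with parameters $(x,a,b)\in M\times\R^2$. These sets are placed in $S^3$ by stereographic projection. The central estimate, proved in Section \ref{s:area}, is that their perimeters never exceed $W(\Sigma)/4$. The reason is that, when one sheet of $\Sigma$ hides another, we can always compare a curve with a curve lying farther from $x$ on the same rays. Nonpositive curvature gives this comparison the favourable sign.

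On the boundary of the parameter space our sets are not round balls. They are only star-shaped, or comparable with a hemisphere. After the preliminaries of Section \ref{s:pre}, we therefore construct in Section \ref{s:red} a map to $\R^5$ which does not vanish below the level $2\pi^2$ and which converts such order properties into sign conditions. For this we use the Allen--Cahn energy, whose role in min-max theory is due to Guaraco \cite{Gu}; for its low energy solutions on $S^3$ see \cite{CG,Hi}. In Section \ref{s:proof} a degree computation shows that the map must vanish somewhere on the family if the genus is positive.

\section{Preliminaries}\label{s:pre}

\subsection{Cylindrical coordinates}\label{ss:cyl}

Let $Z=\R\times S^2$ carry the product metric $ds^2+\gamma$, where $\gamma$ is the round metric, and let $\pr:Z\to S^2$ be the projection. We call $\partial_s$ the upward vertical direction, and we write $E+t$ for the vertical translate of $E\subset Z$. We identify $Z$ with $\R^3\setminus\{0\}$ through $z=e^s\omega$, and with $S^3$ minus two poles through $(\tanh s,\omega\sech s)\in\R\times\R^3$. The round metric of $S^3$ is then $w(s)(ds^2+\gamma)$, and the perimeter of $E$ in $S^3$ is $P(E)$, where
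\[
w(s):=\sech^2s,\qquad P(E):=\int_{\partial^*E}w\,d\mathcal H^2 .
\]

Until Subsection \ref{ss:t2}, $M$ is as in Theorem \ref{t:1}. By scaling we assume $\kappa\in\{0,-1\}$, and we set
\[
S(r)=r,\ \ s(r)=\log r\quad(\kappa=0);\qquad S(r)=\sinh r,\ \ s(r)=\log\big(2\tanh\tfrac r2\big)\quad(\kappa=-1).
\]
Thus $ds=dr/S$, $S'\ge1$ and $S'^2+\kappa S^2=1$. A global orthonormal frame identifies all tangent spaces with $\R^3$. For $x\in M$ define
\[
\Psi_x:M\to\R^3,\qquad\Psi_x(\exp_x(r\omega))=e^{s(r)}\omega .
\]
This is a diffeomorphism onto $\R^3$ or onto a ball. It depends smoothly on $x$, and its differential at $x$ is the identity. In this chart we write
\[
\tilde g:=S^{-2}g=ds^2+\gamma_s,\qquad Q:=\nabla^2r-\frac{S'}S(g-dr^2),\qquad r=\dist(x,\cdot).
\]

\begin{lem}\label{l:comp}
We have $Q\ge0$, and $\gamma\le\gamma_s\le\gamma_{s'}$ for $s\le s'$. If $Q$ vanishes at a point, then $\gamma_s=\gamma$ along the segment joining $x$ to that point.
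\end{lem}

\begin{proof}
A nonzero normal Jacobi field with $Y(0)=0$ satisfies $|Y|''\ge-\kappa|Y|$. Hence
\[
S|Y|'-S'|Y|=S\,Q(Y,Y)/|Y|=S^2(|Y|/S)'
\]
starts from zero and is nondecreasing. Since $|Y|/S$ is the $\gamma_s$-length of $Y'(0)$, the assertions follow.
\end{proof}

Let $\Sigma$ be a closed immersed surface with local unit normal $n$, and put $u:=g(n,\nabla r)$. We denote by $\tilde\nabla$, $\tilde\Delta$, $d\tilde\sigma$ the gradient, Laplacian and area form induced on $\Sigma$ by $\tilde g$. Taking the trace of $\nabla^2s=S^{-1}\nabla^2r-S'S^{-2}dr^2$ over $T\Sigma$ gives
\begin{equation}\label{eq:lap}
|\tilde\nabla s|^2=1-u^2,\qquad\tilde\Delta s=2S'u^2-SHu+S\tr_\Sigma Q .
\end{equation}
If $x\notin\Sigma$, we define for every Borel function $\zeta:\Sigma\to\R$
\[
J(\zeta):=\int_\Sigma\big(-\tanh\zeta\;\tilde\Delta s+w(\zeta)\,u^2\big)\,d\tilde\sigma .
\]
The next lemma is a form of the monotonicity identity of Simon \cite{Si}. Its last part is the known Li--Yau inequality.

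\begin{lem}\label{l:J}
{\rm(i)} $\displaystyle J(\zeta)\le\tfrac14W_\kappa(\Sigma)-\int_\Sigma(1+\tanh\zeta)\,S^{-1}\tr_\Sigma Q\,d\sigma$.

\noindent{\rm(ii)} $J(\zeta)\le\frac12\sup(1+\tanh\zeta)\,W(\Sigma)$.

\noindent{\rm(iii)} If $W_\kappa(\Sigma)<32\pi$, then $\Sigma$ is embedded.
\end{lem}

\begin{proof}
Put $\phi=S'+\tanh\zeta$. Integration by parts gives $\int S'\tilde\Delta s\,d\tilde\sigma=\kappa\int S^2(1-u^2)\,d\tilde\sigma$. Using \eqref{eq:lap} and the identity $w(\zeta)-\kappa S^2-2S'\phi=-\phi^2$, we find
\[
J(\zeta)=\tfrac14W_\kappa(\Sigma)-\int_\Sigma\Big(\frac H2-\frac{\phi u}S\Big)^2d\sigma-\int_\Sigma\frac\phi S\tr_\Sigma Q\,d\sigma .
\]
This implies (i).

Next, $\int\tilde\Delta s\,d\tilde\sigma=0$ yields $2\int u^2d\tilde\sigma\le\int S|Hu|\,d\tilde\sigma$. By Cauchy--Schwarz, $\int S|Hu|\,d\tilde\sigma\le W/2$. As $w(\zeta)\le2(1+\tanh\zeta)$, we get
\[
J(\zeta)\le\int(1+\tanh\zeta)(2u^2-\tilde\Delta s)\,d\tilde\sigma\le\int(1+\tanh\zeta)\,S|Hu|\,d\tilde\sigma ,
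\]
and (ii) follows.

Finally, let $x$ be a point of $\Sigma$ of multiplicity $k$. By \eqref{eq:lap}, the $\tilde g$-divergence of $(1+S')\tilde\nabla s$ is at least $-S^2(H^2/4+\kappa)$. Integrating over $\{r>r_0\}$ and letting $r_0\to0$ gives $4\pi k\le W_\kappa/4$.
\end{proof}

\subsection{Minimal surfaces of small area in the round sphere}

We use the following results.

\begin{thm}[{\cite[Theorem A]{MN}}]\label{t:MN}
A closed connected embedded surface of positive genus in $S^3$ has $W_1\ge8\pi^2$, with equality exactly for Clifford tori.
\end{thm}

By conformal invariance, the same holds for $W_\kappa$ in $\M_\kappa$.

\begin{thm}[{\cite[Theorem 1]{HT}, \cite[Appendix B]{Gu}}]\label{t:HT}
Let $\e_j\to0$, and let $v_j$ solve $-\e_j^2\Delta v_j=2v_j(1-v_j^2)$ on a Riemannian manifold, with $|v_j|\le1$. Assume that the measures $\frac38\big(\e_j|\nabla v_j|^2+\e_j^{-1}(1-v_j^2)^2\big)d{\rm vol}$ have bounded mass. Then a subsequence of them converges, as Radon measures, to the weight of a stationary integral varifold of codimension one. Moreover $v_j\to2\chi_E-1$ in $L^1_{\rm loc}$ for a set $E$ of finite perimeter, and the multiplicity of the varifold is odd a.e.\ on $\partial^*E$ and even a.e.\ elsewhere.
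\end{thm}

\begin{lem}\label{l:var}
Let $V$ be a stationary integral $2$-varifold in $S^3$ with mass in $(0,8\pi)$. Assume that, for some set $E$ of finite perimeter, its multiplicity is odd a.e.\ on $\partial^*E$ and even a.e.\ elsewhere. If the mass is less than $2\pi^2$, or if the support is a union of meridians joining the two poles, then $V$ is a great sphere of multiplicity one.
\end{lem}

\begin{proof}
By the monotonicity formula for the cone over $V$, the density of $V$ is everywhere less than $2$. The link of a tangent cone is thus a geodesic net \cite{AA} with edges of multiplicity one and at most three edges at each vertex.

The chain mod $2$ associated with $V$ has no boundary. By White's theorem \cite{Wh}, this property passes to limits of integral varifolds with locally bounded first variation, and hence to tangent cones. So there are no triple junctions, and the link is a single great circle.

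By Allard's theorem \cite{All}, $V$ is a smooth embedded minimal surface of multiplicity one. It is connected, as each component has area at least $4\pi$. If its area is less than $2\pi^2$, it has genus zero by Theorem \ref{t:MN}, so it is a great sphere by Almgren's theorem \cite{Alm}. If it is a union of meridians, smoothness at the poles gives the same conclusion.
\end{proof}

\section{Reduction to a finite-dimensional map}\label{s:red}

This section does not involve $M$. On $Z$ consider the finite measure $d\mu=w(s)\,ds\,d\omega$ and the operator $\Delta_\mu=\Delta-2\tanh s\,\partial_s$. Let $\U:=\{v\in L^2(\mu):|v|\le1\}$, with the $L^2$ topology, and set
\[
\E_\e(v):=\frac38\int_Z\Big(\e|\nabla v|^2+\frac{(1-v^2)^2}\e\Big)d\mu\in[0,\infty].
\]
This functional approximates $P$. We prefer it to the usual Allen--Cahn energy of $S^3$ because it can be decreased without destroying monotonicity in $s$.

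For a unit vector $e\in\R^3$, let $Z_e=\{\omega\cdot e>0\}$ and let $R_e$ be the reflection across $\partial Z_e$. We call $v$ \emph{$e$-polarized} if $v\ge v\circ R_e$ on $Z_e$. The signed distance from $\partial Z_e$ is $\rho_e=\arcsin(\omega\cdot e)$. A \emph{profile} is an odd nondecreasing Lipschitz function $q$ with $q=1$ on some half-line $[\Lambda,\infty)$. Given a profile, we put $q_e:=q(\rho_e/\e)$.

\begin{pro}\label{p:F}
There is $c>0$ with the following property. Fix $\beta_1<2\pi^2$, $\beta_2<8\pi$ and a profile $q$. For all small $\e>0$ there is a continuous map $F=(F_0,F_1,F'):\U\to\R\times\R\times\R^3$ such that:
\begin{itemize}
\item[\rm(i)] $F(\pm1)=(\pm2\pi^2,0,0)$;
\item[\rm(ii)] $F_1(v)\ge0$ if $v$ is nondecreasing in $s$, and $F_1(v)\le0$ if $v$ is nonincreasing in $s$;
\item[\rm(iii)] $F'(v)\cdot e\ge-c/3$ if $v$ is $e$-polarized, or $v\ge q_e$, or $v\le q_e$;
\item[\rm(iv)] $|F(v)|\ge c$ if $\E_\e(v)\le\beta_1$, or if $v$ is independent of $s$ and $\E_\e(v)\le\beta_2$, or if $v\ge q_e$ for some $e$.
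\end{itemize}
\end{pro}

We need two lemmas. The first locates the low critical values of $\E_\e$.

\begin{lem}\label{l:gap}
Let $\e_j\to0$, and let $v_j\in\U$ solve $-\e_j^2\Delta_\mu v_j=2v_j(1-v_j^2)$ with $\E_{\e_j}(v_j)\to\beta$. Assume that $\beta<2\pi^2$, or that $\beta<8\pi$ and the $v_j$ are independent of $s$. Then $\beta\in\{0,4\pi\}$.
\end{lem}

\begin{proof}
We first show that no energy is lost at the poles. Each $v=v_j$ is smooth, with bounded derivatives. Write $\e=\e_j$ and
\[
k(s)=\int_{S^2}\e v_s^2\,d\omega,\qquad I(s)=\frac12\int_{S^2}\Big(\e|\nabla v|^2+\frac{(1-v^2)^2}\e\Big)d\omega-k(s).
\]
The equation gives $I'=-2k\tanh s$. So $I$ decreases away from $s=0$, and $k$ is integrable because $I$ is bounded. Since $I\ge-k$, it follows that $I\ge0$. From $\E_\e(v)=\frac34\int(I+k)w\,ds$ we now get $I(\pm1)\le C$, and then $\int_{|s|>1}k\le C$, with $C$ independent of $j$. Hence the energy in $\{|s|>N\}$ is at most $Ce^{-2N}$ for $N\ge1$.

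Regard $v_j$ as a function on $Z\times(\R/\mathbb Z)$, with the metric $ds^2+\gamma+w^2d\vartheta^2$. On functions independent of $\vartheta$ the Laplacian is $\Delta_\mu$, so Theorem \ref{t:HT} applies. The limit varifold and the limit set are invariant in $\vartheta$. Their slices are an integral $2$-varifold $V$ in $Z$ and a set $E\subset Z$, related by the same parity condition, and $V$ is stationary for the area weighted by $w$. In other words, $V$ is stationary in $S^3$ minus the poles.

By the tail estimate, $V$ has mass $\beta$ in $S^3$, and mass $O(r^2)$ in the balls of radius $r$ about the poles. A cutoff argument then shows that $V$ is stationary in all of $S^3$. If the $v_j$ are independent of $s$, its support is a union of meridians. We conclude by Lemma \ref{l:var}.
\end{proof}

To decrease the energy we use the standard convex splitting of the Allen--Cahn functional. Let
\[
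\|v\|_*^2=\int(\e^2|\nabla v|^2+4v^2)\,d\mu,\qquad G(v)=2v^2-\tfrac12(1-v^2)^2 .
\]
Then $\frac{4\e}3\E_\e(v)=\frac12\|v\|_*^2-\int G(v)\,d\mu$. The function $G'(v)=6v-2v^3$ is increasing on $[-1,1]$, and $G'(\pm1)=\pm4$. For $v\in\U$, let $Tv\in H^1(\mu)$ be the weak solution of
\[
(4-\e^2\Delta_\mu)Tv=G'(v).
\]
The fixed points of $T$ solve the equation in Lemma \ref{l:gap}.

\begin{lem}\label{l:T}
The map $T:\U\to H^1(\mu)$ is continuous, preserves order, fixes $\pm1$ and takes values in $\U$. It preserves the classes of $e$-polarized functions, of functions nondecreasing in $s$, and of functions nonincreasing in $s$. Moreover
\begin{equation}\label{eq:decr}
\E_\e(Tv)+\frac3{8\e}\|v-Tv\|_*^2\le\E_\e(v).
\end{equation}
\end{lem}

\begin{proof}
The first sentence follows from the Lax--Milgram theorem and the weak maximum principle. Testing the equation with $v-Tv$ and using the convexity of $G$ gives \eqref{eq:decr}. If $v$ is $e$-polarized, then $Tv-(Tv)\circ R_e$ is a supersolution on $Z_e$ with zero trace, so it is nonnegative there.

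It remains to show that $y=(4-\e^2\Delta_\mu)^{-1}f$ is nondecreasing in $s$ whenever $f$ is bounded and nondecreasing in $s$. By mollification we may assume that $f$ has bounded derivatives of all orders. By interior estimates so does $y$, hence $y_s\in H^1(\mu)$. Differentiating the equation gives
\[
(4+2\e^2w-\e^2\Delta_\mu)\,y_s=f_s\ge0,
\]
and therefore $y_s\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:F}]
Consider the moments
\[
m(v):=\int_{S^3}v\cdot(1,\ \tanh s,\ \omega\sech s)\,d{\rm vol}_{S^3}\in\R\times\R\times\R^3 .
\]

\noindent{\bf Step 1:} {\sl There is $c\in(0,1)$ such that $|m(v)|\ge c$ whenever $\e\le c$ and $\E_\e(v)\le4\pi+c$.}

Otherwise the Modica--Mortola compactness and lower bound \cite{Mo} produce a set $E\subset S^3$ with $P(E)\le4\pi$ and $m(2\chi_E-1)=0$. This set has half the volume of $S^3$, so it is a hemisphere by the isoperimetric theorem. But a hemisphere has nonzero first moment.

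\medskip\noindent{\bf Step 2:} {\sl Definition of $F$.}

Let $\mathcal A\subset\U$ be the set of functions satisfying one of the first two conditions in (iv). It is compact and invariant under $T$. By Lemma \ref{l:gap}, for small $\e$ it contains no fixed point of $T$ with energy at least $4\pi+c$. Fix such an $\e$. We claim that, for some $k$, we have $\E_\e(T^kv)\le4\pi+c$ for all $v\in\mathcal A$.

If not, \eqref{eq:decr} yields $v_i\in\mathcal A$ with $\E_\e(Tv_i)>4\pi+c$ and $\|v_i-Tv_i\|_*\to0$. Along a subsequence $v_i\to v$ in $\U$, and so $Tv_i\to Tv$ in $H^1(\mu)$. Then $v=Tv$ and $\E_\e(v)\ge4\pi+c$, a contradiction.

Set $F:=m\circ T^k$. Step 1 and Lemma \ref{l:T} give (i), (ii), the first case of (iii) and the first two cases of (iv).

\medskip\noindent{\bf Step 3:} {\sl Functions comparable with $q_e$.}

The function $T^kq_e$ is odd under $R_e$ and $e$-polarized, so it is nonnegative on $Z_e$. Its energy is at most $\E_\e(q_e)\le C(q)$. Hence $T^kq_e\to\sgn(\omega\cdot e)$ in $L^1(\mu)$ as $\e\to0$, uniformly in $k$ and $e$.

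If $v\ge q_e$, then $T^kv\ge T^kq_e$. So $T^kv$ is $L^1$-close to $1$ on $Z_e$ and is at most $1$ elsewhere, which gives $F'(v)\cdot e\ge-o(1)$. The case $v\le q_e$ is symmetric. Finally, for $v\ge q_e$,
\[
F_0(v)+F'(v)\cdot e\ge\int_{S^3}T^kq_e\,(1+e\cdot\omega\sech s)\,d{\rm vol}_{S^3}=\frac{8\pi}3-o(1).
\]
This completes (iii) and (iv).
\end{proof}

\section{Area estimates}\label{s:area}

\subsection{The radial family}

For $O\subset Z$ define
\[
O[a,b]:=\bigcup_{a\le t\le b}(O+t)\quad\text{if }a\le b,\qquad O[a,b]:=\bigcap_{b\le t\le a}(O+t)\quad\text{if }b\le a .
\]
Let $\Omega\subset M$ be a bounded open set with smooth boundary $\Sigma$ and outer normal $n$. Given $x\in M$, let $\mathcal L$ be the set of $y\in\Sigma\setminus\{x\}$ such that $u(y)>0$ and the ray from $x$ through $y$ does not meet $\overline\Omega$ after $y$. This condition is stable under small changes of $x$ and $y$ and under $C^1$-small changes of $\Sigma$.

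\begin{pro}\label{p:area}
Let $x\notin\Sigma$ and $O=\Psi_x(\Omega)\setminus\{0\}$. For all $a,b\in\R$,
\begin{align}
P(O[a,b])&\le\tfrac14W_\kappa(\Sigma)-\int_{\mathcal L}\big(1+\tanh(s+b)\big)S^{-1}\tr_\Sigma Q\,d\sigma,\label{eq:A1}\\
P(O[a,b])&\le\tfrac12\big(1+\tanh(b+\max\nolimits_\Sigma s)\big)\,W(\Sigma).\label{eq:A2}
\end{align}
\end{pro}

The main step is the next lemma, in which $\Sigma$ is identified with its image in $Z$. We state it for semialgebraic subsets of $Z\subset\R^4$, so that the sets in the proof split into finitely many smooth cells, and bounded curves have finite length (see \cite{BCR}).

\begin{lem}\label{l:sweep}
Assume that $\Sigma\subset Z$ is semialgebraic and real-analytic. Let $O$ be either of the two open sides of $\Sigma$ in $Z$, and compute $u$ with the normal pointing out of $O$. Put $\Sigma_\pm=\{\pm u>0\}$. For $(s,\omega)\in\Sigma_+$ let
\[
s^+:=\inf\{s'>s:(s',\omega)\in O\}\in(s,\infty].
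\]
Given $a\le b$, define $\zeta=\min\{s^++a,\ s+b\}$ on $\Sigma_+$ and $\zeta=s+a$ elsewhere. Then $P(O[a,b])\le J(\zeta)$.
\end{lem}

\begin{proof}
The set $\Sigma_0=\{u=0\}$, where $\partial_s$ is tangent to $\Sigma$, does not depend on the metric. It is a proper analytic subset of each component of $\Sigma$, because it misses the highest point. So $\Sigma_0$, the apparent contour $\mathcal C:=\pr(\Sigma_0)$ and $\Sigma\cap\pr^{-1}(\mathcal C)$ all have dimension at most one.

Put $t=b-a$. For all but countably many $t$, the set $\Sigma_-\cap(\Sigma_++t)$ has dimension at most one. Since $J(\zeta)$ is continuous in $b$ and the perimeter is lower semicontinuous, we may assume that this is the case and that $t>0$.

Let $E=O[0,t]$ and $w_a(s)=w(s+a)$, so that $P(O[a,b])=\int_{\partial^*E}w_a\,d\mathcal H^2$. Over $S^2\setminus\mathcal C$, the surface $\Sigma$ is locally a finite union of disjoint graphs. Hence $\partial^*E\subset A_0\cup A_-\cup(A_++t)$, where
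\[
A_0=\partial^*E\cap\pr^{-1}(\mathcal C),\qquad A_-=\Sigma_-\setminus E,\qquad A_+=\{y\in\Sigma_+:s^+\ge s+t\}.
\]
As $\gamma\le\gamma_s$, we obtain
\begin{equation}\label{eq:split}
P(O[a,b])\le\int_{A_0}w_a\,d\mathcal H^2+\int_{A_-}w_a(s)\,d\tilde\sigma+\int_{A_+}w_a(s+t)\,d\tilde\sigma .
\end{equation}
For $\tau\in\R$ let $V_\tau=\{y\in\Sigma_+:\tau-t<s<\tau<s^+\}$, and write $A^\tau=A\cap\{s=\tau\}$ for any set $A$.

\medskip\noindent{\bf Step 1:} {\sl For almost every $\tau$, with line integrals taken in the metric $\tilde g$,}
\begin{equation}\label{eq:slice}
-\int_{V_\tau}\tilde\Delta s\,d\tilde\sigma\ \ge\ \mathcal H^1(A_0^\tau)+\int_{A_+^{\tau-t}}|\tilde\nabla s|-\int_{\Sigma_+^\tau}|\tilde\nabla s|-\int_{(\Sigma_-\setminus A_-)^\tau}1 .
\end{equation}

We take $\tau$ such that $\tau$ and $\tau-t$ are regular values of $s|_\Sigma$, and such that these two levels meet $\Sigma\cap\pr^{-1}(\mathcal C)$ and $\Sigma_-\cap(\Sigma_++t)$ in finite sets. We also require that $(\partial^*E)^\tau$ agree with the reduced boundary of the slice $E^\tau$ up to an $\mathcal H^1$-null set. Almost every $\tau$ qualifies.

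The left side of \eqref{eq:slice} is the flux of $\tilde\nabla s$ into $V_\tau$. Let $\tilde n$ be the $\tilde g$-unit normal of $\Sigma$. The outward flux through a boundary arc is the integral along it of the one-form
\[
\varpi:={\rm vol}_{\tilde g}(\tilde n,\partial_s,\,\cdot\,),\qquad\text{which satisfies}\quad|\varpi(Y)|\le|d\pr(Y)|_{\gamma_s}.
\]
In particular, the part of the boundary lying over a finite subset of $S^2$ contributes nothing.

Over $S^2\setminus\mathcal C$ there are three kinds of boundary arcs.
\begin{itemize}
\item The arcs of $\Sigma_+^\tau$. Here the inward flux density is $-|\tilde\nabla s|$.
\item The arcs of $A_+^{\tau-t}$. Here it is $|\tilde\nabla s|$.
\item Arcs on which $s^+=\tau$ and $s>\tau-t$. Moving vertically up to height $\tau$ maps them injectively into $(\Sigma_-\setminus A_-)^\tau$. Since $\gamma_s\le\gamma_\tau$, their total flux is bounded in absolute value by the $\tilde g$-length of that set.
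\end{itemize}
These arcs account for the last three terms of \eqref{eq:slice}. It remains to show that the inward flux over $\mathcal C$ is at least $\mathcal H^1(A_0^\tau)$.

Let $f(\omega)=\sup\{s\le\tau:(s,\omega)\in O\}\in[-\infty,\tau]$. Up to null sets, $E^\tau=\{f>\tau-t\}$, and $V_\tau$ is the graph of $f$ over $\{\tau-t<f<\tau\}$. After finitely many points are removed, $\mathcal C$ is a finite union of smooth arcs $\Gamma$ with the following properties. The curves $\{\tau\}\times\Gamma$ and $\{\tau-t\}\times\Gamma$ miss $\Sigma$. The function $f$ has one-sided limits $f^+\ge f^-$ along $\Gamma$, each smooth or identically $-\infty$. Either $f^+\equiv f^-$, or $f^+>f^-$ on all of $\Gamma$. We name the two sides of $\Gamma$ after these limits.

If $f^+\equiv f^-$, the two sides contribute opposite fluxes or none, and $\Gamma$ is not part of the reduced boundary of $E^\tau$. If $f^+<\tau-t$, there is again no flux and no boundary.

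In the remaining case, $\max\{f^-,\tau-t\}<f^+<\tau$. The graph of $f^+$ over $\Gamma$ lies in $\Sigma$, and near it $O$ has no points over the minus side. Hence $\Sigma$ is tangent to the wall $\R\times\Gamma$ along this graph, and $\tilde n$ is horizontal and points to the minus side. Now $\pr$ preserves orientation on $V_\tau$, so the graph inherits from $V_\tau$ the orientation that $\Gamma$ has as boundary of the plus side. Choose oriented coordinates $(y^1,y^2,s)$ in which the plus side is $\{y^1<0\}$. Then $\Gamma$ is oriented by $\partial_2$ and $dy^1(\tilde n)>0$. Since $\tilde n,\partial_s,\partial_2$ are orthogonal, $\varpi(\partial_2)=-|\partial_2|_{\gamma_{f^+}}$. So the inward flux through the graph of $f^+$ is exactly the length of $\Gamma$ measured with $\gamma_{f^+}$. There are two possibilities.
\begin{itemize}
\item $f^->\tau-t$. Then $\Gamma$ is not part of the reduced boundary of $E^\tau$. The graph of $f^-$ also bounds $V_\tau$, and the absolute value of its flux is at most the length of $\Gamma$ measured with $\gamma_{f^-}\le\gamma_{f^+}$. So the net inward flux over $\Gamma$ is nonnegative.
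\item $f^-<\tau-t$. Then $\{\tau\}\times\Gamma$ is an arc of $A_0^\tau$, and the minus side contributes no flux. The inward flux is at least $\mathcal H^1(\Gamma)$, because $\gamma_{f^+}\ge\gamma$.
\end{itemize}
This proves \eqref{eq:slice}.

\medskip\noindent{\bf Step 2:} {\sl Conclusion.}

A point $y$ belongs to $V_\tau$ exactly when $s(y)+a<\tau+a<\zeta(y)$. Multiply \eqref{eq:slice} by $w_a(\tau)$ and integrate in $\tau$. Using the coarea formula, the fact that $A_0$ is vertical, and $|\tilde\nabla s|\le1$, we get
\[
\begin{aligned}
-\int_\Sigma\big(\tanh\zeta-\tanh(s+a)\big)\tilde\Delta s\,d\tilde\sigma\ \ge\ &\int_{A_0}w_a\,d\mathcal H^2+\int_{A_+}w_a(s+t)|\tilde\nabla s|^2d\tilde\sigma\\
&-\int_{\Sigma_+}w_a(s)|\tilde\nabla s|^2d\tilde\sigma-\int_{\Sigma_-\setminus A_-}w_a(s)\,d\tilde\sigma .
\end{aligned}
\]
We also have
\[
-\int_\Sigma\tanh(s+a)\,\tilde\Delta s\,d\tilde\sigma=\int_\Sigma w_a(s)|\tilde\nabla s|^2d\tilde\sigma,
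\]
\[
\int_\Sigma w(\zeta)u^2d\tilde\sigma\ge\int_{\Sigma_-}w_a(s)u^2d\tilde\sigma+\int_{A_+}w_a(s+t)u^2d\tilde\sigma .
\]
Adding the three relations and using $|\tilde\nabla s|^2+u^2=1$ shows that $J(\zeta)$ dominates the right side of \eqref{eq:split}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:area}]
Suppose first that $\Sigma$ is as in Lemma \ref{l:sweep}. If $a\le b$, apply the lemma to $O$. If $b\le a$, apply it to $O'=Z\setminus\overline O$ and the interval $[b,a]$; up to a null set, $O'[b,a]$ is the complement of $O[a,b]$. In both cases $P(O[a,b])\le J(\zeta)$, where $\zeta=s+b$ on $\mathcal L$ and $\zeta\le b+\max_\Sigma s$ everywhere. In the second case the last bound holds because $O'$ contains all points above $\Sigma$. Now \eqref{eq:A1} and \eqref{eq:A2} follow from Lemma \ref{l:J}.

In general, approximate a defining function of $O$ in $C^2$ by polynomials, on a compact slab of $Z$ containing $\Sigma$. This gives sets $O_j$ to which the first part applies, with boundaries $\Sigma_j\to\Sigma$ in $C^2$. Almost every vertical line is transverse to $\Sigma$, and on such a line the slices of $O_j[a,b]$ converge in measure to that of $O[a,b]$. Hence $P(O[a,b])\le\liminf P(O_j[a,b])$. The energies and the areas converge. The integral over $\mathcal L$ is lower semicontinuous, by the stability of $\mathcal L$ and Fatou's lemma. So both inequalities pass to the limit.
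\end{proof}

The curvature term in \eqref{eq:A1} gives a uniform gain, which will also settle the equality case.

\begin{cor}\label{c:slack}
Assume that $W_\kappa(\Sigma)\le8\pi^2$ and that $\overline\Omega$ is not isometric to a domain in $\M_\kappa$. Let $B\subset M$ be compact. Then there are $\beta<2\pi^2$ and $\eta>0$ with the following property. If $\Sigma'=\partial\Omega'$ is $\eta$-close to $\Sigma$ in $C^1$ and $W(\Sigma')\le W(\Sigma)+\eta$, then
\[
P\big((\Psi_x(\Omega')\setminus\{0\})[a,b]\big)\le\beta\qquad\text{for all }x\in B\setminus\Sigma',\ a,b\in\R .
\]
\end{cor}

\begin{proof}
By \eqref{eq:A2}, there is $b_0$ such that these perimeters are at most $1$ when $b\le b_0$. So let $b\ge b_0$, and fix $x\in B$, possibly on $\Sigma$.

By assumption $\gamma_s\ne\gamma$ on a nonempty open subset of $\Psi_x(\Omega)$. By Sard's theorem, some ray from $x$ meets this subset and is transverse to $\Sigma\setminus\{x\}$. Its last point $y$ in $\overline\Omega$ belongs to $\mathcal L$, and $Q(y)\ne0$ by Lemma \ref{l:comp}. Since $Q\ge0$, $Q(\nabla r,\cdot)=0$ and $u(y)\neq0$, we have $\tr_\Sigma Q(y)>0$.

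By the stability of $\mathcal L$, the integral in \eqref{eq:A1} has a positive lower bound for all base points near $x$, all $\Sigma'$ that are $C^1$-close to $\Sigma$, and all $b\ge b_0$. Cover $B$ by finitely many such neighbourhoods and take $\eta$ small.
\end{proof}

\subsection{Neighbourhoods of shadows}

As $a\to-\infty$ and $b\to\infty$, the set $O[a,b]$ tends to the cylinder over the shadow $\pr(O)$. We shall join this cylinder to the whole of $Z$ by thickening the shadow. The estimate we need comes from the Fiala--Hartman inequality for parallel curves \cite{Ha}. We include a proof.

\begin{lem}\label{l:shadow}
Let $U\subset S^2$ be nonempty, open and connected, with perimeter $\ell$. For every $t>0$, the set $U_t=\{\dist(\cdot,U)<t\}$ has perimeter at most $\sqrt{\ell^2+4\pi^2}$.
\end{lem}

\begin{proof}
Hausdorff convergence of sets implies $L^1$ convergence of their $t$-neighbourhoods, so we may argue by approximation. Mollify $\chi_U$, choose a suitable regular superlevel set, and keep the component containing a given large compact connected subset of $U$. This gives smooth connected domains converging to $U$ in Hausdorff distance, with perimeters at most $\ell+o(1)$. Hence we may assume that $U$ is smooth.

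Let $t_1$ be small, let $t_0=t_1^2$, and choose a finite set $N\subset U$ with $U\subset N_{t_0}$. For $t\ge t_0$, the set $N_t$ is a connected finite union of discs. Denote its area by $A(t)$ and its perimeter by $L(t)$. For all but finitely many $t$ with $L(t)>0$, the boundary consists of circular arcs meeting at concave corners, with turning angles $-\alpha_i$, $0<\alpha_i<\pi$. For these $t$ we have $A'=L$ and, by Gauss--Bonnet,
\[
L'=\int_{\partial N_t}k_g-\sum_i2\tan\frac{\alpha_i}2\le\int_{\partial N_t}k_g-\sum_i\alpha_i=2\pi\chi(N_t)-A\le2\pi-A .
\]
The Voronoi cells of $N$ are star-shaped, so $L/\sin t$ is nonincreasing and $L$ has no upward jumps. Thus $L^2+(2\pi-A)^2$ is nonincreasing for $t\ge t_0$.

Finally, $A(t_1)-A(t_0)\le|U_{t_1}|-|U|=\ell t_1+O(t_1^2)$. So $L\le\ell+O(t_1)$ somewhere in $[t_0,t_1]$, and therefore $L(t)^2\le\ell^2+4\pi^2+O(t_1)$ for $t\ge t_1$. Let $t_1\to0$.
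\end{proof}

\section{Proof of the main theorems}\label{s:proof}

\subsection{Proof of Theorem \ref{t:1}}

Assume that $W_\kappa(\Sigma)\le8\pi^2$. By Lemma \ref{l:J} (iii), $\Sigma$ is embedded. As $M$ is diffeomorphic to $\R^3$, the surface bounds a bounded connected open set $\Omega$, and it is orientable of genus $p\ge1$.

If $\overline\Omega$ is isometric to a domain in $\M_\kappa$, Theorem \ref{t:MN} shows that $W_\kappa(\Sigma)=8\pi^2$ and that this domain is bounded by a Clifford torus. Conversely, any such domain gives equality. So it suffices to assume that $\overline\Omega$ is not isometric to a domain in $\M_\kappa$, and to reach a contradiction.

Choose concentric closed balls with $\overline\Omega\subset{\rm int}\,B'$ and $B'\subset{\rm int}\,B$, and let $\beta,\eta$ be given by Corollary \ref{c:slack}. Since $\pi^2<12$, we can fix $\theta>1$ such that
\[
\beta_1:=\theta^2\beta<2\pi^2,\qquad\beta_2:=2\theta\sqrt{\pi^4+4\pi^2}<8\pi .
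\]
By truncating $\tanh$, choose a profile $q$ for which $\mathfrak e:=\frac38\big(q'^2+(1-q^2)^2\big)$ has $\int_\R\mathfrak e\le\theta$. Define $\lambda:\R\to(-L,L)$ by $\tanh\lambda(s)=\theta^{-1}\tanh s$, where $\tanh L=\theta^{-1}$. Then
\begin{equation}\label{eq:window}
0<\lambda'\le1,\qquad w(s)\,ds=\theta\,w(\lambda)\,d\lambda .
\end{equation}
The remaining constants will be chosen in the order $\delta$, $R$, $t_0$, $\e$.

\medskip\noindent{\bf Step 1:} {\sl Flattening the surface near the base point.}

Let $d$ be a smooth function on $M$ which is negative in $\Omega$, positive outside $\overline\Omega$, and equal to the signed distance near $\Sigma$. Let $X$ be a smooth vector field on $B$ with nondegenerate zeros, equal to $-\nabla d$ near $\Sigma$ and to the inward unit radial field on $B\setminus B'$. Through the frame, we regard $X$ as a map to $\R^3$.

For $x$ near $\Sigma$, the function $f_x=d\circ\Psi_x^{-1}$ satisfies $f_x(z)=d(x)-X(x)\cdot z+O(|z|^2)$. Let $\psi:[0,\infty)\to[0,1]$ be smooth, with $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. For $x\in B$ and small $\delta>0$ put
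\[
\hat f_x(z)=f_x(z)+\psi\Big(\frac{|d(x)|}{2\delta^2}\Big)\psi\Big(\frac{|z|}\delta\Big)\Big[d(x)\,\psi\Big(\frac{2e^{2L+8}|z|}\delta\Big)-X(x)\cdot z-f_x(z)\Big].
\]
The correction vanishes unless $|d(x)|\le4\delta^2$ and $|z|\le2\delta$. Its $z$-derivatives of order $i\le2$ are $O(\delta^{2-i})$. So the surfaces $\Psi_x^{-1}\{\hat f_x=0\}$ are $O(\delta)$-close to $\Sigma$ in $C^1$, and their energy is $W(\Sigma)+O(\delta^2)$. Fix $\delta$ so small that they satisfy the hypotheses of Corollary \ref{c:slack} with $\eta/2$ in place of $\eta$. We also require that $B\cap\{|d|\le4\delta^2\}$ lie in $B'$, and that $X=-\nabla d$ be a unit vector there.

Let $O_x=\{\hat f_x<0\}\setminus\{0\}\subset Z$. Let $\rho_x$ be the signed distance from $\partial O_x$ in the product metric, positive in $O_x$ and truncated to $[-4,4]$. It is jointly continuous on $B\times Z$. Put $s_2=\log\delta-4$ and $s_1=s_2-2L$. For $R$ large we have $|s_1|\le R-L$ and:
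\begin{itemize}
\item[(a)] $\rho_x=-4$ on $\{s\ge R-L\}$;
\item[(b)] if $\pm d(x)\ge\delta^2$, then $\rho_x=\mp4$ on $\{s\le L-R\}$;
\item[(c)] if $|d(x)|\le2\delta^2$ and $e=X(x)$, then $\rho_x=\rho_e$ on $\{s_1\le s\le s_2\}$, and $\rho_x-\rho_e$ does not change sign on $\{s\le s_2\}$;
\item[(d)] if $x\in B\setminus B'$, then $\rho_x$ is $X(x)$-polarized.
\end{itemize}
Properties (a) and (b) follow from compactness and $\hat f_x(0)=d(x)$. In case (c), $O_x$ coincides with $Z_e$ for $s_1-4\le s\le s_2+4$. On $\{s\le s_2+4\}$ it is contained in $Z_e$ if $d(x)\ge0$, and it contains $Z_e$ if $d(x)\le0$. In case (d), convexity of balls gives $O_x\subset Z_{X(x)}$. So every point of $Z_{X(x)}$ is at least as close to $O_x$ as its mirror image.

\medskip\noindent{\bf Step 2:} {\sl A family on which $F$ does not vanish.}

Define
\[
\rho_{x,a,b}(s,\omega)=\max_{a\le t\le b}\rho_x(s-t,\omega)\ \ (a\le b),\qquad\rho_{x,a,b}(s,\omega)=\min_{b\le t\le a}\rho_x(s-t,\omega)\ \ (b\le a).
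\]
Our parameter set is a square with a segment attached at one corner,
\[
\mathcal P=\big([-R,R]^2\times\{0\}\big)\cup\big(\{(-R,R)\}\times[0,5]\big).
\]
For $x\in B$ and $(a,b,h)\in\mathcal P$ put
\[
v_{x,a,b,h}(s,\omega)=q\Big(\frac{\rho_{x,a,b}(\lambda(s),\omega)+h}\e\Big).
\]
This defines a continuous map $B\times\mathcal P\to\U$. Let $F$ be given by Proposition \ref{p:F}. We claim that, for small $\e$,
\begin{equation}\label{eq:nonzero}
|F(v_{x,a,b,h})|\ge c\qquad\text{on }B\times\mathcal P .
\end{equation}

Choose a smooth metric on $\R^3$ which equals the product metric on $\{s\ge-R-L-2\}$. Consider the parallel surfaces, in this metric, of the compact smooth family $\{\hat f_x=0\}$, $x\in B$. We obtain $t_0\in(0,1)$, independent of $x$, with two properties. First, $\rho_x$ is smooth with unit gradient on $\{|\rho_x|<t_0,\ s>-R-L-1\}$. Second, for $|t|<t_0$ the set $\{\rho_x>t\}$ agrees on $\{s\ge-R-L\}$ with $\Psi_x(\Omega_{x,t})$, where $\Omega_{x,t}$ satisfies the hypotheses of Corollary \ref{c:slack}. Here $x\in\partial\Omega_{x,t}$ for at most one $t$. We take $\e$ with $\Lambda\e<t_0$.

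Let $h=0$ and $\rho=\rho_{x,a,b}$. At each point, $\rho$ is touched from one side by a translate of $\rho_x$. Hence $|\nabla\rho|=1$ a.e.\ on $\{|\rho|<t_0,\ |s|<L\}$. Moreover $\{\rho>t\}=\{\rho_x>t\}[a,b]$. By \eqref{eq:window}, the coarea formula and Corollary \ref{c:slack},
\[
\E_\e(v_{x,a,b,0})\le\theta\int_{\{|s|<L\}}\frac1\e\,\mathfrak e\Big(\frac\rho\e\Big)|\nabla\rho|\,d\mu\le\theta\beta\int_\R\mathfrak e\le\beta_1 .
\]

Now let $(a,b)=(-R,R)$ and $h\in[0,5]$. If $d(x)\le-\delta^2$, then $v\equiv1$ by (b). If $|d(x)|\le2\delta^2$, then $v\ge q_{X(x)}$ by (c). If $d(x)\ge\delta^2$, then (a) and (b) give
\[
v=q\big((\hat\rho+h)/\e\big),\qquad\hat\rho(\omega):=\max_{s\in\R}\rho_x(s,\omega),
\]
which is independent of $s$. For $|t|<t_0$, the cylinder $\R\times\{\hat\rho>t\}$ is the increasing limit of $\{\rho_x>t\}[-N,N]$ as $N\to\infty$, so its perimeter $P$ is at most $\beta$. Since $\int_\R w=2$, the set $\{\hat\rho>t\}\subset S^2$ has perimeter less than $\pi^2$. This applies in particular to the connected set $U=\{\hat\rho>0\}=\pr(O_x)$. Outside $U$ we have $\hat\rho=-\dist(\cdot,U)$. By Lemma \ref{l:shadow}, $\{\hat\rho>t\}$ has perimeter at most $\sqrt{\pi^4+4\pi^2}$ for all $t<t_0$. Also $|\nabla\hat\rho|=1$ a.e.\ on $\{\hat\rho<t_0\}$. The coarea formula now gives $\E_\e(v)\le\beta_2$.

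In every case, Proposition \ref{p:F} (iv) yields \eqref{eq:nonzero}.

\medskip\noindent{\bf Step 3:} {\sl Boundary behaviour.}

Let $\sigma_0,\sigma_1:[0,\frac12]\to[-R,R]^2$ be the two paths along the boundary of the square from $(-R,-R)$ to $(-R,R)$. The first follows the side $a=-R$. The second follows the sides $b=-R$, $a=R$ and $b=R$. For $t\in[0,1]$ put $\sigma_t=(1-t)\sigma_0+t\sigma_1$, and extend each $\sigma_t$ to a path $[0,1]\to\mathcal P$ by running linearly along the attached segment. Let $D=B\times[0,1]$ and
\[
V:D\times[0,1]\to\U,\qquad V(x,t,\tau)=v_{x,\sigma_t(\tau)} .
\]
Then $V=-1$ at $\tau=0$, by (a), and $V=1$ at $\tau=1$. For every $\tau$ the following hold.
\begin{itemize}
\item[(1)] If $t=0$, then $V$ is nonincreasing in $s$.
\item[(2)] If $t=1$, then $V$ is nondecreasing in $s$ when $d(x)\ge\delta^2$, and nonincreasing in $s$ when $d(x)\le-\delta^2$.
\item[(3)] If $t=1$ and $|d(x)|\le2\delta^2$, then $V\ge q_{X(x)}$ or $V\le q_{X(x)}$.
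\item[(4)] If $x\in B\setminus B'$, then $V$ is $X(x)$-polarized.
\end{itemize}
It is enough to check the corresponding properties of $\rho_{x,a,b}$ for $|s|<L$.

By (a), $\rho_{x,-R,b}(s,\cdot)=\sup_{s'\ge s-b}\rho_x(s',\cdot)$, which gives (1). Also by (a), $\rho_{x,a,-R}=-4$, so (2) and (3) are trivial on the side $b=-R$.

For (2) we use (b). If $d(x)\ge\delta^2$, then $\rho_{x,R,b}=-4$ and $\rho_{x,a,R}(s,\cdot)=\sup_{s'\le s-a}\rho_x(s',\cdot)$. If $d(x)\le-\delta^2$, then $\rho_{x,R,b}(s,\cdot)=\inf_{s'\le s-b}\rho_x(s',\cdot)$ and $\rho_{x,a,R}=4$.

For (3), let $\max\{a,b\}=R$, $m=\min\{a,b\}$ and $e=X(x)$. The value $\rho_{x,a,b}(s,\omega)$ is the maximum or the minimum of $\rho_x(\cdot,\omega)$ over $[s-R,s-m]$. If $L-m\le s_2$, all these intervals lie below $s_2$, and the sign condition in (c) applies. Otherwise they all contain $s_1$, so the maximum is at least $\rho_e$ and the minimum is at most $\rho_e$. The attached segment was treated in Step 2.

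Finally, (4) follows from (d).

\medskip\noindent{\bf Step 4:} {\sl Conclusion.}

Let $\alpha:B\to[0,1]$ be continuous, with $\alpha=0$ on $B'$ and $\alpha=1$ on $\partial B$. Define $\xi=(\xi_1,\xi'):\partial D\to\R\times\R^3$ by
\[
\xi_1=(1-\alpha)\big(t\,\sgn(d)\,(|d|-\delta^2)_+-(1-t)\big),\qquad\xi'=\big(\alpha+t\,(2\delta^2-|d|)_+\big)X .
\]
By (1)--(4) and Proposition \ref{p:F} (ii), (iii),
\begin{equation}\label{eq:sign}
(F_1,F')(V)\cdot\xi\ge-\tfrac c3|\xi|\qquad\text{on }\partial D\times[0,1].
\end{equation}

We compare $\xi$ with $\xi^*:=(td-(1-t),X)$, which is defined on all of $D$. On $\partial D$ we have $\xi\cdot\xi^*>0$. So $\xi$ does not vanish and has the same degree as $\xi^*$. The zeros of $\xi^*$ are the points with $X(x)=0$, $d(x)>0$ and $t=1/(1+d(x))$, and $\partial_t\xi_1^*>0$ there. Up to a global sign, the degree is thus the sum of the indices of $-X$ in $B\setminus\overline\Omega$. The field $-X$ points out of both $B$ and $\Omega$, so the Poincar\'e--Hopf theorem gives
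\[
\pm\deg\xi=\chi(B)-\chi(\overline\Omega)=1-(1-p)=p\ne0 .
\]

Extend $\xi/|\xi|$ to a continuous map $\bar\xi:D\to\R^4$ with $|\bar\xi|\le1$, and put
\[
\Phi:=F\circ V+\tfrac{2c}3\,(0,\bar\xi):\ D\times[0,1]\to\R^5 .
\]
By \eqref{eq:nonzero}, $\Phi$ has no zero. Its first component is negative at $\tau=0$ and positive at $\tau=1$. By \eqref{eq:sign}, its last four components have positive scalar product with $\bar\xi$ on $\partial D\times[0,1]$. So, on the boundary of the five-dimensional ball $D\times[0,1]$, the linear homotopy from $\Phi$ to $(2\tau-1,\bar\xi)$ avoids the origin. The latter map has degree $\pm p\ne0$, hence $\Phi$ has a zero. This contradiction proves the theorem. \hfill$\Box$

\subsection{Proof of Theorem \ref{t:2}}\label{ss:t2}

By enlarging $C$, we may assume that $|\Sigma|$ is small, and then also that $W(\Sigma)\le16\pi^2$. A closed connected surface in $\R^N$ has diameter at most a constant times $(|\Sigma|\int|\vec H|^2)^{1/2}$, see \cite[Lemma 1.1]{Si}. Applying this to an isometric embedding of $M$, we find that $\Sigma$ lies in a ball $B_\rho(o)$ with $\rho=C|\Sigma|^{1/2}$.

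We lower the curvature by a radial conformal factor; see \cite{LS} for this device in greater generality. On $B_{2\rho}(o)$ the function $r=\dist(o,\cdot)$ is convex, and $\nabla^2(r^2/2)=g+O(r^2)$. Let $\varphi$ be smooth, convex and nondecreasing on $[0,2\rho)$, with $\varphi=0$ on $[0,\rho]$ and $\int_0^{2\rho}e^\varphi=\infty$. Put
\[
f=\tfrac14(\kappa+C_1\rho^2)\,r^2+\varphi(r),\qquad\hat g=e^{2f}g .
\]
The metric $\hat g$ is complete on the open ball $B_{2\rho}(o)$. For a plane $\Pi$ with unit normal $n$, the sectional curvatures satisfy
\[
e^{2f}\hat K(\Pi)=K(\Pi)-\tr_\Pi\nabla^2f-(\partial_nf)^2\le0,
\]
provided $C_1=C_1(M,g)$ is large and $\rho$ is small. Theorem \ref{t:1}, applied to $\hat g$ with curvature bound $0$, gives
\[
\begin{aligned}
8\pi^2\le\int_\Sigma(H+2\partial_nf)^2d\sigma&=W(\Sigma)+4\int_\Sigma\big(\tr_\Sigma\nabla^2f+(\partial_nf)^2\big)d\sigma\\
&\le W(\Sigma)+4\kappa|\Sigma|+C\rho^2|\Sigma| .
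\end{aligned}
\]
Since $\rho^2\le C|\Sigma|$, the proof is complete. \hfill$\Box$

\begin{thebibliography}{99}\small
\bibitem{All} W. K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972).
\bibitem{AA} W. K. Allard, F. J. Almgren, The structure of stationary one dimensional varifolds with positive density, Invent. Math. 34 (1976).
\bibitem{Alm} F. J. Almgren, Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem, Ann. of Math. 84 (1966).
\bibitem{BK} J. Bernstein, D. Ketover, Willmore energy and minimal fillings, arXiv:2610.26331.
\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, Real Algebraic Geometry, Springer, 1998.
\bibitem{CG} J. Chen, P. Gaspar, Mean curvature flow and low energy solutions of the parabolic Allen--Cahn equation on the three-sphere, arXiv:2107.09140.
\bibitem{CY} D. Christodoulou, S.-T. Yau, Some remarks on the quasi-local mass, Contemp. Math. 71 (1988).
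\bibitem{Gu} M. Guaraco, Min-max for phase transitions and the existence of embedded minimal hypersurfaces, J. Differential Geom. 108 (2018).
\bibitem{Ha} P. Hartman, Geodesic parallel coordinates in the large, Amer. J. Math. 86 (1964).
\bibitem{Hi} F. Hiesmayr, Rigidity of low index solutions on $S^3$ via a Frankel theorem for the Allen--Cahn equation, arXiv:2007.08701.
\bibitem{HT} J. Hutchinson, Y. Tonegawa, Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory, Calc. Var. 10 (2000).
\bibitem{IMM1} N. Ikoma, A. Malchiodi, A. Mondino, Embedded area-constrained Willmore tori of small area in Riemannian three-manifolds I: Minimization, Proc. London Math. Soc. 115 (2017); arXiv:1411.4396.
\bibitem{IMM2} N. Ikoma, A. Malchiodi, A. Mondino, Embedded area-constrained Willmore tori of small area in Riemannian three-manifolds II: Morse theory, Amer. J. Math. 139 (2017).
\bibitem{Kl} B. Kleiner, An isoperimetric comparison theorem, Invent. Math. 108 (1992).
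\bibitem{KMS} E. Kuwert, A. Mondino, J. Schygulla, Existence of immersed spheres minimizing curvature functionals in compact 3-manifolds, Math. Ann. 359 (2014).
\bibitem{LM} T. Lamm, J. Metzger, Minimizers of the Willmore functional with a small area constraint, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013).
\bibitem{LeF} P. G. LeFloch, Willmore inequalities beyond the injectivity radius, arXiv:2610.40546.
\bibitem{LY} P. Li, S.-T. Yau, A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces, Invent. Math. 69 (1982).
\bibitem{LS} A. Lytchak, S. Stadler, Improvements of upper curvature bounds, Trans. Amer. Math. Soc. 373 (2020).
\bibitem{MN} F. C. Marques, A. Neves, Min-max theory and the Willmore conjecture, Ann. of Math. 179 (2014).
\bibitem{Mo} L. Modica, The gradient theory of phase transitions and the minimal interface criterion, Arch. Rational Mech. Anal. 98 (1987).
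\bibitem{MR} A. Mondino, T. Rivi\`ere, Willmore spheres in compact Riemannian manifolds, Adv. Math. 232 (2013).
\bibitem{MonRos} S. Montiel, A. Ros, Minimal immersions of surfaces by the first eigenfunctions and conformal area, Invent. Math. 83 (1986).
\bibitem{NW} R. Ni, P. Wang, The Willmore conjecture for 2-tori in the $n$-sphere, arXiv:2612.14351.
\bibitem{Rit} M. Ritor\'e, Optimal isoperimetric inequalities for three-dimensional Cartan--Hadamard manifolds, Clay Math. Proc. 2 (2005).
\bibitem{Ros} A. Ros, The Willmore conjecture in the real projective space, Math. Res. Lett. 6 (1999).
\bibitem{Ros2} A. Ros, The isoperimetric problem, Clay Math. Proc. 2 (2005).
\bibitem{Scha} C. Scharrer, Some geometric inequalities for varifolds on Riemannian manifolds based on monotonicity identities, arXiv:2105.13211.
\bibitem{Schu} F. Schulze, Optimal isoperimetric inequalities for surfaces in any codimension in Cartan--Hadamard manifolds, Geom. Funct. Anal. 30 (2020).
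\bibitem{Si} L. Simon, Existence of surfaces minimizing the Willmore functional, Comm. Anal. Geom. 1 (1993).
\bibitem{Wh} B. White, Currents and flat chains associated to varifolds, with an application to mean curvature flow, Duke Math. J. 148 (2009).
\bibitem{Will} T. J. Willmore, Note on embedded surfaces, An. \c Sti. Univ. ``Al. I. Cuza'' Ia\c si 11B (1965).
\end{thebibliography}

\end{document}
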